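\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{warning}[thm]{Warning}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\hg}{\widehat{\fg}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sW}{\mathcal{W}}
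\newcommand{\Whit}{\mathsf{Whit}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\md}{\text{--}\mathsf{mod}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\uHom}{\underline{\on{Hom}}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Ch}{\on{Ch}}
\newcommand{\ind}{\on{ind}}
\newcommand{\id}{\on{id}}
\newcommand{\vol}{\on{vol}}
\newcommand{\heart}{\heartsuit}
\newcommand{\Step}[1]{\medskip\noindent\emph{Step #1.}}

\begin{document}

\title{The affine Skryabin theorem for arbitrary nilpotent elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Modules over the principal affine $\sW$-algebra are known to form the Whittaker model of the category of Kac--Moody representations. We prove the same statement for every nilpotent element, every good grading, and every level.

In the course of the proof, we show that generalized Whittaker invariants and coinvariants agree for all categorical representations of the loop group.

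There are two applications. Every simple module over an affine $\sW$-algebra is the Drinfeld--Sokolov reduction of a simple Kac--Moody module. Moreover, every affine $\sW$-algebra has a semi-infinite cohomology pairing, which makes its renormalized derived categories at levels $k$ and $-k-2h^\vee$ dual.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $G$ be a simple algebraic group over $\bC$, with Lie algebra $\fg$ and normalized invariant form $(-|-)$. Let $f\in\fg$ be nilpotent, and let $\fg=\bigoplus_{j\in\mathbb{Z}}\fg_j$ be a \emph{good grading} for $f$. This means that $f\in\fg_{-2}$, and that $\on{ad}_f:\fg_j\to\fg_{j-2}$ is injective for $j\geq 1$ and surjective for $j\leq 1$. Such a grading always exists by the Jacobson--Morozov theorem. Fix a level $k\in\bC$, which is allowed to be critical.

Quantum Drinfeld--Sokolov reduction \cite{FF,KRW} attaches to these data a vertex algebra $\sW=\sW^k(\fg,f)$. It also attaches to each smooth module $N$ over the Kac--Moody algebra $\hg_k$ a complex $C(N)$ whose cohomology groups are $\sW$-modules.

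\subsection{}

For finite $\sW$-algebras, Skryabin's theorem \cite{Skr} identifies the category of all modules with a category of Whittaker modules for $\fg$. Raskin \cite{whit} proved an affine version for principal $f$. In that version, the Whittaker objects lie in the \emph{renormalized} derived category $\hg_k\md$ of Frenkel--Gaitsgory \cite{FG}, which carries an action of the loop group $G((t))$.

To our knowledge, no such description of all $\sW$-modules has been available for any other non-zero orbit. The purpose of this paper is to give one for all orbits.

\subsection{Whittaker models}

Define:
\[
\fm=\fg_1[[t]]\oplus\fg_{\geq 2}((t)),\qquad \psi(xt^m)=-(f|x)\,\delta_{m,-1}.
\]
The functional $\psi$ on $\fg((t))$ restricts to a character of the Lie algebra $\fm$. Let $M\subset G((t))$ be the subgroup with Lie algebra $\fm$. For an even grading, $M$ is the loop group of $\exp(\fg_{>0})$. In general, $\fg_1[[t]]$ is the Lagrangian in $\fg_1((t))$ that defines the neutral fields of \cite{KRW}.

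A DG category $\sC$ with a strong action of $G((t))$ at level $k$ has twisted invariants $\sC^{M,\psi}$ and twisted coinvariants $\sC_{M,\psi}$ (see \S\ref{ss:av}).

\begin{thm}\label{t:coinv}
For every such $\sC$, there is an equivalence $\sC_{M,\psi}\simeq\sC^{M,\psi}$, functorial in $\sC$.
\end{thm}

We write $\Whit(\sC)$ for $\sC_{M,\psi}$, and $p:\sC\to\Whit(\sC)$ for the projection.

\subsection{The main theorem}\label{ss:main}

Let $\sW\md^\heart$ be the abelian category of all modules over the vertex algebra $\sW$. No grading or finiteness condition is imposed.

The algebra $\sW$ is strongly generated by fields $J^u$ indexed by a homogeneous basis of the centralizer $\fg^f$. For $u\in\fg_{-j}$, the field $J^u$ has weight $\Delta_u=1+j/2$. In \S\ref{ss:deg}, we choose real numbers $1<s_0<s_1<\cdots$ tending to infinity. Let $\sW_n$ be the universal $\sW$-module generated by a vector $v_n$ with:
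\begin{equation}\label{eq:rel}
J^u_{(m)}v_n=0\quad\text{whenever}\quad m+\tfrac12>s_n\big(\Delta_u-\tfrac12\big).
\end{equation}
Let $\sW\md$ be the ind-completion of the thick subcategory of $D^+(\sW\md^\heart)$ generated by the modules $\sW_n$.

\begin{thm}\label{t:main}
Drinfeld--Sokolov reduction factors through $\Whit(\hg_k\md)$ and induces an equivalence:
\[
\Whit(\hg_k\md)\simeq\sW\md.
\]
More precisely, the left hand side has a $t$-structure whose bounded below part is identified by Drinfeld--Sokolov reduction with $D^+(\sW\md^\heart)$, and the modules $\sW_n$ correspond to compact generators.
\end{thm}

\subsection{Applications}

The theorem has consequences that do not mention DG categories. In \S\ref{s:groups}, we define compact open subgroups $K_n\subset G((t))$. We show in Corollary \ref{c:simple} that Drinfeld--Sokolov reduction is exact (up to a shift) and fully faithful on $(K_n,\psi)$-integrable modules, and that it preserves simplicity. Every simple $\sW$-module arises in this way, whether or not it has positive energy.

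In Corollary \ref{c:dual}, we construct a perfect pairing between modules over $\sW^k(\fg,f)$ and modules over $\sW^{-k-2h^\vee}(\fg,f)$. It plays the role of semi-infinite cohomology for these non-linear algebras.

\subsection{Topological algebras and renormalization}

The operator product expansions of $\sW$ are non-linear and in general not known explicitly. This makes it impractical to compare $\on{Ext}$ groups on the two sides of Theorem \ref{t:main}.

We avoid doing so by the method of \cite{sinf}. A $t$-exact functor to vector spaces that is conservative on bounded below objects determines a topological DG algebra. If that algebra lies in degree zero, the bounded below category is the derived category of its heart. The whole category is then recovered from its compact objects by renormalization. The theorem is thereby reduced to a statement about abelian categories and to the cohomology of one sequence of complexes.

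The duality of Corollary \ref{c:dual} uses a second result of \cite{sinf}: the equivariance of semi-infinite cohomology, which is obtained there from the modular character of the loop group.

\subsection{Relation to earlier work}

Our plan of proof is the one Raskin used for principal $f$ in \cite{whit}: approximate $M$ by compact open subgroups, and compute the reductions of the modules induced from them. Theorem \ref{t:coinv} for principal $f$ is due to Beraldo \cite{Ber} for $GL_n$ and to Raskin \cite{whit} in general. For semi-infinite cohomology of principal $\sW$-algebras, see Dhillon \cite{Dhi}.

For other orbits, the results we know concern smaller classes of modules. For example, Arakawa \cite{Ara} proved exactness of the reduction on the Kazhdan--Lusztig category, and Creutzig--Dhillon--Nakatsuka \cite{CDN} study the image of that category at irrational levels. Generalized Whittaker models of categories with an action of $G$ itself are studied in \cite{DF}.

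Our subgroups are Moy--Prasad subgroups \cite{MP}. They are modeled on those used for $p$-adic groups by Rodier \cite{Rod} and M\oe glin--Waldspurger \cite{MW}. Comparing categories of invariants by crossing walls in an apartment is an idea that appears in Yang's work \cite{Yan}. The degeneration to a Heisenberg algebra in \S\ref{ss:gen} is in the spirit of Losev's treatment of finite $\sW$-algebras \cite{Los}.

\subsection{Leitfaden}

The subgroups are introduced in \S\ref{s:groups}, and Theorem \ref{t:coinv} is proved in \S\ref{s:coinv}. In \S\ref{s:km}, we construct the compact generators and the $t$-structure. The computations with the Drinfeld--Sokolov complex are in \S\ref{s:ds}; they do not depend on \S\ref{s:coinv}. These results are combined in \S\ref{s:proof} to prove Theorem \ref{t:main}, and \S\ref{s:app} contains the applications.

\subsection{Conventions}

We use higher categorical language as in \cite{sinf}. DG categories are cocomplete and functors are continuous, except when we pass to compact or bounded below objects. Gradings are cohomological, and $\uHom$ denotes the complex of morphisms. For a subalgebra $\fl$ on which $\psi$ is a character, $\bC_{\pm\psi}$ is the corresponding one-dimensional module.

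\section{Compact open subgroups}\label{s:groups}

\subsection{}

In this section, we construct a sequence of compact open subgroups approximating $M$. It is chosen so that consecutive terms differ inside a finite dimensional Heisenberg group.

\subsection{Degrees}\label{ss:deg}

A \emph{monomial} is an element $xt^m$ with $0\neq x\in\fg_j$ for some $j$. For a real number $s>1$, define its \emph{depth} to be $m+sj/2$, and define its \emph{degree} by:
\begin{equation}\label{eq:deg}
\deg_s(xt^m)=\frac{s-1}{2}-\Big(m+\frac{sj}{2}\Big)=\frac{s(1-j)}{2}-\Big(m+\frac12\Big).
\end{equation}
Depth is additive under the bracket. The functional $\psi$ is non-zero only in depth $s-1$. The Kac--Moody cocycle is non-zero only on pairs whose depths add up to $0$.

The closed span of the monomials of positive depth is the Lie algebra of a prounipotent compact open subgroup of $G((t))$. The central extension is split over it by the standard section. We denote closed subalgebras of such algebras and the corresponding subgroups by matching letters.

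Call $s>1$ a \emph{wall} if some monomial has $\deg_s=0$. The walls are rational numbers with bounded denominators, and they include the odd integers greater than $1$. Choose non-walls $1<s_0<s_1<\cdots$ with exactly one wall between any two consecutive terms.

\subsection{}

Let $\fk_n$ be the closed span of the monomials with $\deg_{s_n}<0$, i.e., of depth greater than $(s_n-1)/2$. It is a Lie subalgebra. Brackets of its elements have depth greater than $s_n-1$, so $\psi$ is a character of $\fk_n$. Set:
\[
\fk_n^+=\fk_n\cap\fg_{\geq 1}((t)),\qquad \fk_n^-=\fk_n\cap\fg_{\leq 0}((t)).
\]

As a function of $s$, the degree \eqref{eq:deg} decreases for $j\geq 2$, is constant for $j=1$, and increases for $j\leq 0$. This has the following consequences.
\begin{itemize}
\item The algebras $\fk_n^+$ increase, and their union is $\fm$. Each contains $\fg_{\geq 1}[[t]]$ with a finite codimension, which we denote by $\nu_n$.
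\item The algebras $\fk_n^-$ decrease, and eventually lie in any given $t^i\fg[[t]]$. The character $\psi$ vanishes on them.
\item For $n\leq n'$, we have $\fk_n\cap\fk_{n'}=\fk_n^+\oplus\fk_{n'}^-$. As the groups are prounipotent, this gives:
\begin{equation}\label{eq:iwahori}
K_n\cap K_{n'}=K_n^+K_{n'}^-.
\end{equation}
\end{itemize}

\begin{example}
For the principal grading of $\mathfrak{sl}_2$ and $s_0$ close to $1$, the algebra $\fk_0$ is spanned by $et^{\geq -1}$, $ht^{\geq 1}$ and $ft^{\geq 2}$. The walls $5/3$ and $7/3$ remove $ft^2$ and $ft^3$. The wall $3$ removes $ft^4$ and exchanges $ht$ for $et^{-2}$.
\end{example}

\subsection{Walls}\label{ss:wall}

Fix $n$, and let $\sigma$ be the wall between $s_n$ and $s_{n+1}$. Let $\fq_0\subset\fq$ be the closed spans of the monomials with $\deg_\sigma<0$ and $\deg_\sigma\leq 0$. Let $V$ be the span of those with $\deg_\sigma=0$, so that $\fq=\fq_0\oplus V$.

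No monomial with $j=1$ has degree zero. Hence $V=V_-\oplus V_+$, where $V_-$ is the part with $j\leq 0$ and $V_+$ is the part with $j\geq 2$. We have:
\[
\fk_n=\fq_0\oplus V_-,\qquad \fk_{n+1}=\fq_0\oplus V_+,\qquad a_n:=\dim V_+=\nu_{n+1}-\nu_n.
\]
Comparing depths shows that $[\fq,\fq]\subset\fq_0$ and $\psi([\fq,\fq_0])=0$. Therefore $\omega=\psi([-,-])$ is a skew form on $V=\fq/\fq_0$.

\begin{lem}\label{l:radical}
The radical of $\omega$ is $R=V\cap\fg^f((t))$, and it lies in $V_-$. The form $\omega$ is a perfect pairing between $V_-/R$ and $V_+$.
\end{lem}

\begin{proof}
Under $\psi([-,-])$, the space $\fg_jt^m$ pairs only with $\fg_{2-j}t^{-m-1}$, which has the opposite degree. Up to sign, this pairing is $([f,x]|y)$. So the radical is $V\cap\fg^f((t))$, and the subspaces $V_\pm$ are isotropic. Finally, $\fg^f\subset\fg_{\leq 0}$ because the grading is good.
\end{proof}

Define:
\[
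\fz=\fq_0\oplus R,\qquad \fl=\fq_0\oplus R\oplus V_+.
\]
Then $K_n$, $L$ and $Z$ are normal in $Q$, and $\psi$ is a character of each of them. Moreover, $Q=K_nL$, $Z=K_n\cap L$ and $L=K_{n+1}Z$.

\section{Invariants and coinvariants}\label{s:coinv}

\subsection{}

Throughout this section, $\sC$ is a DG category with a strong action of $G((t))$ at level $k$. We first compare the categories of $K_n$-invariants for consecutive $n$, and then pass to the limit.

\subsection{Averaging}\label{ss:av}

We use the following standard formalism; see \cite{Ber} and \cite{whit}.

Let $H$ be one of the prounipotent groups of \S\ref{s:groups} on which $\psi$ is a character. The twisted invariants $\sC^{H,\psi}$ form a full subcategory of $\sC$, and the inclusion has a continuous right adjoint. We regard this adjoint as an endofunctor $e_H$ of $\sC$, with counit $e_H\to\id$. It is convolution with the exponential $D$-module $\sE_H$ on $H$, normalized like the constant sheaf.

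If $H=H_1H_2$ for closed subgroups $H_1$ and $H_2$, then:
\begin{equation}\label{eq:prod}
e_H\simeq e_{H_1}e_{H_2}\simeq e_{H_2}e_{H_1}
\end{equation}
compatibly with counits. Indeed, the multiplication map is a torsor under the prounipotent group $H_1\cap H_2$, which has trivial de Rham cohomology.

The category $\sC$ is generated by objects invariant under some congruence subgroup, and each congruence subgroup contains $K_n^-$ for $n\gg 0$. Therefore:
\begin{equation}\label{eq:shrink}
\colim_n e_{K_n^-}\xrightarrow{\ \simeq\ }\id.
\end{equation}

Since $M$ is the union of the groups $K_n^+$, its invariants and coinvariants are:
\[
\sC^{M,\psi}=\bigcap_n\sC^{K_n^+,\psi},\qquad \sC_{M,\psi}=\colim_n\sC^{K_n^+,\psi},
\]
where the colimit is along the averaging functors. Precomposition with $p$ identifies functors out of $\sC_{M,\psi}$ with the full subcategory of functors out of $\sC$ that invert the counits $e_{K_n^+}\to\id$.

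\subsection{Crossing a wall}

Define:
\[
\alpha_n=e_{K_{n+1}}:\sC^{K_n,\psi}\to\sC^{K_{n+1},\psi},\qquad
\beta_n=e_{K_n}:\sC^{K_{n+1},\psi}\to\sC^{K_n,\psi}.
\]

\begin{prop}\label{p:wall}
In the notation of \S\ref{ss:wall}, $\alpha_n$ is an equivalence onto the full subcategory $\sC^{L,\psi}\subset\sC^{K_{n+1},\psi}$. Moreover, $\alpha_n[2a_n]$ is left adjoint to $\beta_n$.
\end{prop}

We use the following form of the Stone--von Neumann theorem.

\begin{lem}\label{l:svn}
The functor $e_L:\sC^{K_n,\psi}\to\sC^{L,\psi}$ is an equivalence, with inverse $e_{K_n}[2a_n]$.
\end{lem}

\begin{proof}
Write $K=K_n$ and $a=a_n$. It is enough to show that $\sE_K\star\sE_L\star\sE_K\simeq\sE_K[-2a]$, and similarly with $K$ and $L$ exchanged.

The multiplication $L\times K\to Q$ is a $Z$-torsor. So $\sE_L\star\sE_K$ is a rank one local system on $Q$, normalized like the constant sheaf, and its restriction to $K$ is the exponential local system. Since $K$ has codimension $a$ in $Q$, we obtain an exact triangle:
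\[
\sE_K[-2a]\to\sE_L\star\sE_K\to j_*\mathcal{F},
\]
where $j:Q\setminus K\to Q$ is the open embedding. Left convolution with $\sE_K$ commutes with $j_*$, so we must show that $\sE_K\star\mathcal{F}=0$.

This $D$-module is $(K,\psi)$-equivariant on both sides. As $K$ is normal, its $!$-restriction to the coset over a geometric point $b$ of $(Q/K)\setminus 0=V_+\setminus 0$ is right equivariant against both $\psi$ and $\psi+\omega(b,-)$. These characters of $K$ are distinct by Lemma \ref{l:radical}, so the restriction vanishes. Right equivariant $D$-modules on $Q\setminus K$ are $D$-modules on the finite type scheme $V_+\setminus 0$. Hence vanishing at all geometric points gives $\sE_K\star\mathcal{F}=0$.

The same argument applies after exchanging $K$ and $L$, because $Q/L=V_-/R$ is dual to $V_+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:wall}]
Objects of $\sC^{K_n,\psi}$ are $Z$-equivariant, and $L=K_{n+1}Z$. By \eqref{eq:prod}, $\alpha_n$ is therefore the equivalence of Lemma \ref{l:svn} followed by the inclusion $\sC^{L,\psi}\subset\sC^{K_{n+1},\psi}$.

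On $\sC^{K_{n+1},\psi}$, we similarly have $e_{K_n}\simeq e_{K_n}e_Z\simeq e_{K_n}e_L$. Here $e_L$ is right adjoint to the above inclusion, and $e_{K_n}:\sC^{L,\psi}\to\sC^{K_n,\psi}$ has left adjoint $e_L[2a_n]$ by the lemma.
\end{proof}

\subsection{Passage to the limit}

\begin{prop}\label{p:limit}
The averaging functors $e_{K_n}$ and the projection $p$ induce equivalences:
\[
\sC^{M,\psi}\xrightarrow{\ \simeq\ }\lim_{n,\,\beta_n}\sC^{K_n,\psi},\qquad
\colim_{n,\,\alpha_n}\sC^{K_n,\psi}\xrightarrow{\ \simeq\ }\sC_{M,\psi}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:shrink}, the functor $c\mapsto(e_{K_n^-}c)_n$ is an equivalence $\sC\simeq\lim_n\sC^{K_n^-}$, with inverse $(c_n)\mapsto\colim c_n$. If $c\in\sC^{M,\psi}$, then $c_n=e_{K_n^-}c$ is $(K_n,\psi)$-equivariant by \eqref{eq:iwahori} and \eqref{eq:prod}. Conversely, suppose every $c_n$ is $(K_n,\psi)$-equivariant. Then $c_{n'}$ is $(K_n^+,\psi)$-equivariant for all $n'\geq n$, so the colimit is as well. Finally, $e_{K_n^-}$ agrees with $\beta_n$ on $\sC^{K_{n+1},\psi}$. This gives the first equivalence.

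For the second, consider the full subcategories:
\[
\sC_{n,n'}=\sC^{K_n\cap K_{n'},\psi}\subset\sC^{K_n^+,\psi},\qquad n\leq n'.
\]
They increase with $n'$, and the inclusions have the continuous right adjoints $e_{K_{n'}^-}$. By \eqref{eq:shrink}, their colimit over $n'$ is $\sC^{K_n^+,\psi}$. For $n<n'$, the functor $e_{K_{n+1}^+}$ maps $\sC_{n,n'}$ to $\sC_{n+1,n'}$ by \eqref{eq:iwahori} and \eqref{eq:prod}. Thus $\sC_{M,\psi}=\colim_{n\leq n'}\sC_{n,n'}$. The diagonal is cofinal, and its transition functors are the $\alpha_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:coinv}]
The limit along the functors $\beta_n$ is the colimit along their left adjoints $\alpha_n[2a_n]$. Shifting the $n$th term by $2\nu_n$ identifies this with the colimit along the $\alpha_n$. Now apply Proposition \ref{p:limit}. All the functors and isomorphisms used come from convolution with $D$-modules on $G((t))$, so the equivalence is functorial in $\sC$.
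\end{proof}

\begin{cor}\label{c:ff}
The functors $p:\sC^{K_n,\psi}\to\Whit(\sC)$ are fully faithful and have continuous right adjoints. Their images generate $\Whit(\sC)$.
\end{cor}

\begin{proof}
By Proposition \ref{p:wall}, the transition functors in the colimit of Proposition \ref{p:limit} are fully faithful and have continuous right adjoints.
\end{proof}

\section{Kac--Moody representations}\label{s:km}

\subsection{}

We now take $\sC=\hg_k\md$ and abbreviate $\Whit(\sC)$ to $\Whit$. In this section, we determine the effect of crossing a wall on induced modules. This provides compact generators and a $t$-structure for $\Whit$.

\subsection{Recollections}\label{ss:recall}

We refer to \cite[\S 23]{FG} and \cite[\S\S 9, 11]{sinf} for the following facts, and to \cite{whit} for the versions with a character.

The category $\hg_k\md$ is compactly generated and has a strong action of $G((t))$ at level $k$. It has a $t$-structure whose bounded below part is the bounded below derived category of smooth modules. Its compact objects are bounded.

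For a closed subalgebra $\mathfrak{h}$ as in \S\ref{ss:av} and a bounded below complex $N$ of smooth modules, let $\Ch(\mathfrak{h},N)$ be the continuous Chevalley cochain complex of $N\otimes\bC_{-\psi}$. Suppose $H$ is compact open, and set $P_H=\ind_{\mathfrak{h}}^{\hg_k}\bC_\psi$. Then:
\begin{itemize}
\item $P_H$ is compact, and $\uHom(P_H,N)\simeq\Ch(\mathfrak{h},N)$.
\item $\hg_k\md^{H,\psi}$ is generated by $P_H$ and is closed under truncations. An object $N$ of it lies in degrees $\geq 0$ if and only if $\uHom(P_H,N)$ does.
\item The heart of $\hg_k\md^{H,\psi}$ consists of the smooth modules on which the operators $x-\psi(x)$, $x\in\mathfrak{h}$, act locally nilpotently. We call these modules \emph{$(H,\psi)$-integrable}.
\end{itemize}
We write $P_n=P_{K_n}$, and we denote its generator by $1_n$.

\subsection{Transition maps}\label{ss:tau}

Let $\mathfrak{a}\subset\mathfrak{b}$ be pronilpotent algebras as above, of finite codimension $a$. A volume form $\vol$ on $\mathfrak{b}/\mathfrak{a}$ defines a \emph{corestriction} map:
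\[
\Ch(\mathfrak{a},N)\to\Ch(\mathfrak{b},N)[a],\qquad\gamma\mapsto\vol\wedge\widetilde{\gamma},
\]
where $\widetilde{\gamma}$ is any extension of $\gamma$ to $\mathfrak{b}$. It is a map of complexes because $\mathfrak{a}$ acts nilpotently on $\mathfrak{b}/\mathfrak{a}$.

Fix volume forms on the spaces $\fk_{n+1}^+/\fk_n^+$. Restriction followed by corestriction gives maps:
\begin{equation}\label{eq:transition}
\Ch(\fk_n,N)[\nu_n]\to\Ch(\fk_n\cap\fk_{n+1},N)[\nu_n]\to\Ch(\fk_{n+1},N)[\nu_{n+1}].
\end{equation}
By Yoneda's lemma, they are induced by morphisms $\tau_n:P_{n+1}[-\nu_{n+1}]\to P_n[-\nu_n]$. Explicitly, $\tau_n$ is the class of the cocycle $\vol\otimes 1_n\in\Ch^{a_n}(\fk_{n+1},P_n)$.

\begin{lem}\label{l:tau}
In the notation of \S\ref{ss:wall}, $\tau_n$ factors as:
\[
P_{n+1}[-\nu_{n+1}]\to P_L[-\nu_{n+1}]\xrightarrow{\ \tau'\ }P_n[-\nu_n],
\]
where the first map is the canonical surjection, and $\tau'$ identifies its source with $e_L(P_n)[-\nu_n]$.
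\end{lem}

\begin{proof}
Write $a=a_n$. Since $\fl/\fz=V_+$, the expression $\vol\otimes 1_n$ is also a cocycle in $\Ch^a(\fl,P_n)$. We let $\tau'$ be its class. The factorization is then clear. It remains to show that $\Ch(\fl,\on{Cone}(\tau'))$ is acyclic.

\Step{1} Let $\sA$ be the quotient of $U(\fq)$ by the relations $x=\psi(x)$ for $x\in\fz$. By Lemma \ref{l:radical}, $\sA$ is the algebra of differential operators on $\mathbb{A}^a$. Here a basis of $V_+$ gives the coordinates $x_1,\ldots,x_a$, and $V_-/R$ gives the constant vector fields.

Under this identification, $\ind_{\fk_n}^{\fq}\bC_\psi$ is the polynomial module $\sO$, and $\ind_{\fl}^{\fq}\bC_\psi$ is the delta module $\sB$ at the origin. The cocycle $\vol\otimes 1\in\Ch^a(\fl,\sO)$ is inflated from a generator of the line:
\[
H^a(V_+,\sO)=\on{Ext}^a_{\sA}(\sB,\sO).
\]
So, up to a shift, $\tau'$ is obtained by the exact functor $\ind_{\fq}^{\hg_k}$ from a non-zero map $\sB[-a]\to\sO$ of complexes of $\sA$-modules.

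Such a map identifies $\sB[-a]$ with the local cohomology of $\sO$ at the origin. Its cone is thus the \v{C}ech complex of $\mathbb{A}^a\setminus 0$. Each term of that complex is a finite sum of $\sA$-modules $E$ on which some $x_i$ acts invertibly.

\Step{2} We show that $\Ch(\fl,\ind_{\fq}^{\hg_k}E)$ is acyclic for such $E$. The PBW filtration on the induced module has associated graded $\on{Sym}(\fg((t))/\fq)\otimes E$, and $\fq$ acts locally nilpotently on the first factor. Since $\Ch(\fl,-)$ commutes with filtered colimits of modules, it is enough to treat $\Ch(\fl,E)$.

By Cartan's formula, the action of $x_i\in\fl$ on $\Ch(\fl,E)$ is null-homotopic. It is also the sum of an invertible operator on $E$ and a commuting, locally nilpotent operator on the exterior algebra. So it is invertible, and the complex is acyclic.
\end{proof}

\subsection{The $t$-structure}

Set $\sP_n=p(P_n)[-\nu_n]\in\Whit$. By Corollary \ref{c:ff}, these objects are compact generators. They generate a $t$-structure on $\Whit$, compatible with filtered colimits. An object $X$ lies in $\Whit^{\geq 0}$ if and only if $\uHom(\sP_n,X)\in\Vect^{\geq 0}$ for all $n$.

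\begin{prop}\label{p:tstr}
\begin{enumerate}
\item The functor $p[-\nu_n]:\hg_k\md^{K_n,\psi}\to\Whit$ is $t$-exact. In particular, $\sP_n\in\Whit^\heart$.
\item The map $p(\tau_n):\sP_{n+1}\to\sP_n$ is an epimorphism in $\Whit^\heart$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{p:wall} and Lemma \ref{l:tau}, $\alpha_n[a_n]$ is an equivalence onto $\hg_k\md^{L,\psi}$ that takes $P_n$ to $P_L$. These two objects determine the $t$-structures on the two sides, so $\alpha_n[a_n]$ is $t$-exact. Moreover, it intertwines $p[-\nu_n]$ and $p[-\nu_{n+1}]$.

The functor in (1) is right $t$-exact by definition. Let $N\in\hg_k\md^{K_n,\psi}$ lie in degrees $\geq 0$, and let $n'$ be any index. By the previous paragraph, $\sP_{n'}$ and $p(N)[-\nu_n]$ come from a connective and a coconnective object of $\hg_k\md^{K_{n''},\psi}$, where $n''=\max(n,n')$. By full faithfulness, the complex of maps between them lies in degrees $\geq 0$. This proves (1).

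For (2), note that $e_L(P_n)=e_{K_{n+1}^+}(P_n)$ by \eqref{eq:prod}. So $p(\tau')$ is an isomorphism by Lemma \ref{l:tau}. The claim now follows by applying (1) to the surjection $P_{n+1}\to P_L$.
\end{proof}

\begin{warning}
The integers $\nu_n$ are unbounded when $f\neq 0$. So no single shift of $p$ is $t$-exact.
\end{warning}

\section{Drinfeld--Sokolov reduction}\label{s:ds}

\subsection{}

This section contains two computations. We show that the system $P_n[-\nu_n]$ pro-represents Drinfeld--Sokolov reduction, and we show that the reduction of $P_n[-\nu_n]$ is $\sW_n$.

\subsection{The complex}\label{ss:complex}

We recall the construction of \cite{KRW}. Let $\fn=\fg_{\geq 1}((t))$. For a smooth module $N$, set:
\[
C(N)=N\otimes\Phi\otimes\Lambda.
\]
Here $\Phi$ is the Fock space of even operators $\Phi_y$, $y\in\fg_1((t))$, with $[\Phi_y,\Phi_{y'}]=-\psi([y,y'])$. The factor $\Lambda$ is the Fock space of odd operators $b_y$ and $c^y$, where $y$ runs over a basis of $\fn$ made of monomials, and $[b_y,c^{y'}]=\delta_{y,y'}$. The vacuum $|0\rangle\in\Phi\otimes\Lambda$ is killed by $\Phi_y$ and $b_y$ for $y\in\fg_{\geq 1}[[t]]$, and by $c^y$ for the remaining $y$. The operators $c^y$ and $b_y$ have cohomological degrees $1$ and $-1$.

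Write $\bar y=y-\psi(y)$. The differential is:
\begin{equation}\label{eq:d}
d=\sum_y\bar y\,c^y+\sum_{y\in\fg_1((t))}\Phi_yc^y-\frac12\sum_{y,y'}c^yc^{y'}b_{[y,y']}.
\end{equation}

If $N$ is the vacuum module, $C(N)$ is a DG vertex algebra, and $\sW$ is its cohomology. In general, $C(N)$ is a DG module over this vertex algebra. The vertex algebra is generated by fields whose modes are the operators above. It is graded by weight as follows. For $x\in\fg_j$, the fields $\bar x$ and $b_x$ have weight $1-j/2$, the field $c^x$ has weight $j/2$, and $\Phi_x$ has weight $1/2$. The differential is the zero mode of a field of weight $1$.

We use the following part of the structure theorem of Kac--Wakimoto.

\begin{thm}[{\cite[Theorem 4.1]{KW}}]\label{t:kw}
The vertex algebra $\sW$ lies in cohomological degree $0$. It is strongly generated by the classes of cocycles $J^u$, where $u$ runs over a homogeneous basis of $\fg^f$. For $u\in\fg_{-j}$, the cocycle $J^u$ has weight $\Delta_u=1+j/2$. The difference $J^u-u$ is a linear combination of normally ordered monomials in the generating fields and their derivatives, each of which has at least two factors or at least one derivative.
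\end{thm}

\subsection{Pro-representability}

Let $|n\rangle\in\Phi\otimes\Lambda$ be obtained from $|0\rangle$ by applying the $b_y$ for all basis monomials $y$ in $\fk_n^+$ but not in $\fg_{\geq 1}[[t]]$. It has cohomological degree $-\nu_n$. We normalize these vectors by $\vol\cdot|n+1\rangle=|n\rangle$.

Applying the operators $c^y$, $y\in\fk_n^+$, to $N\otimes|n\rangle$ yields a subcomplex:
\[
\Ch(\fk_n^+,N)[\nu_n]\subset C(N).
\]
These subcomplexes increase with $n$, and the inclusions between them are the corestriction maps. By restriction from $\fk_n$ to $\fk_n^+$, we obtain maps $\Ch(\fk_n,N)[\nu_n]\to C(N)$ compatible with \eqref{eq:transition}.

\begin{prop}\label{p:prorep}
The map $\colim_n\Ch(\fk_n,N)[\nu_n]\to C(N)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Filter $C(N)$ by the number of creation operators $\Phi_y$ and $b_y$ with $y\notin\fm$, i.e., with $y\in t^{-1}\fg_1[t^{-1}]$. The zeroth step $C_0(N)$ is the union of the subcomplexes $\Ch(\fk_n^+,N)[\nu_n]$.

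No term of \eqref{eq:d} increases this number, since $[\fn,\fn]\subset\fg_{\geq 2}((t))$. The terms that preserve it are the differential of $C_0(N)$ and $\sum_{y\notin\fm}\Phi_yc^y$. So the associated graded complex is $C_0(N)$ tensored with the Koszul complex $\on{Sym}(\fn/\fm)\otimes\bigwedge(\fn/\fm)$. Hence $C_0(N)\to C(N)$ is a quasi-isomorphism.

Next, consider the complexes $\Ch(\fk_n\cap\fk_{n'},N)[\nu_n]$ for $n\leq n'$. Corestriction in $n$ commutes with restriction in $n'$. The colimit over $n'$ is $\Ch(\fk_n^+,N)[\nu_n]$, because cochains are continuous and the algebras $\fk_{n'}^-$ shrink to zero. So the total colimit is $C_0(N)$. The diagonal is cofinal, which gives the claim.
\end{proof}

Define:
\[
\Psi=\colim_n\uHom(P_n[-\nu_n],-):\hg_k\md\to\Vect.
\]
This functor is continuous. By the proposition, it agrees with $C(-)$ on bounded complexes of modules, and in particular on compact objects. It is therefore the Drinfeld--Sokolov functor on the renormalized category. The modes $J^u_{(m)}$ act naturally on $C(-)$, so they define endomorphisms of $\Psi$.

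\subsection{Reduction of the generators}\label{ss:gen}

Fix $n$, and write $s=s_n$ and $r=s-1>0$. For a field $A$ of weight $\Delta$, define:
\[
\deg A_{(m)}=s\big(\Delta-\tfrac12\big)-\big(m+\tfrac12\big).
\]
Then $\bar y$, $\Phi_y$ and $b_y$ have degree $\deg_s(y)$, and $c^y$ has degree $-\deg_s(y)$. None of these degrees is zero. Also, $\deg J^u_{(m)}=\deg_s(ut^m)$, so the relations \eqref{eq:rel} say that the modes $J^u_{(m)}$ of negative degree kill the generator.

Let $v_n=1_n\otimes|n\rangle\in C(P_n)$.

\begin{prop}\label{p:gen}
The cohomology of $C(P_n)$ is concentrated in degree $-\nu_n$. The vector $v_n$ is a cocycle and satisfies \eqref{eq:rel}. The ordered monomials in the modes $J^u_{(m)}$ of positive degree, applied to $v_n$, form a basis of the cohomology.
\end{prop}

\begin{proof}
We degenerate $C(P_n)$ to a complex of free fields.

\Step{1} The vector $v_n$ is killed by the operators $\bar y,\Phi_y,b_y,c^y$ of negative degree. By the PBW theorem, $C(P_n)$ has a basis of ordered monomials in the operators of positive degree, applied to $v_n$.

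Let $F_\lambda$ be the span of the basis vectors of total degree $\leq\lambda$. Then $F_\lambda=0$ for $\lambda<0$, $F_0=\bC v_n$, and each $F_\lambda$ is finite dimensional.

Let $y=xt^m$ and $y'=x't^{m'}$ be monomials whose degrees add up to $\lambda$. We have:
\[
[\bar y,\bar y']=\overline{[y,y']}+\psi([y,y'])+mk(x|x')\delta_{m+m',0}.
\]
The first term has degree $\lambda-r/2$. The second vanishes unless $\lambda=0$, and the third vanishes unless $\lambda=r$. The other generators have scalar commutators, which are non-zero only between opposite degrees.

By induction on the length of monomials, a generator of degree $\mu$ maps $F_\lambda$ to $F_{\lambda+\mu}$. On the associated graded, the currents satisfy the Heisenberg relations $[\bar y,\bar y']=\psi([y,y'])$. Thus $\on{gr}C(P_n)$ is the graded symmetric algebra $\on{Sym}(E)$ on the span $E$ of the generators of positive degree, shifted by $[\nu_n]$. The generators of negative degree act on it by constant coefficient derivations.

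\Step{2} Let $A$ be a normally ordered monomial of weight $\Delta$, with $\ell$ factors of weights $\Delta_1,\ldots,\Delta_\ell$ and with $q$ derivatives in total. Then $A_{(m)}$ is a locally finite sum of products of modes, with indices $m_i$ satisfying $\sum(m_i+1)=m+1-q$. Also $\sum\Delta_i=\Delta-q$. Each such product has total degree:
\begin{equation}\label{eq:loss}
\sum_i\Big(s\Delta_i-(m_i+1)-\frac r2\Big)=\deg A_{(m)}-\Big(q+\frac{\ell-1}{2}\Big)r.
\end{equation}

The zero mode of a field of weight $1$ has degree $r/2$. By \eqref{eq:loss}, the quadratic terms of \eqref{eq:d} have degree $0$, and the cubic term has degree $-r/2$. So $d$ preserves the filtration, and $\on{gr}d$ consists of the quadratic terms. In particular, $dv_n\in F_0$. Since $d$ raises the cohomological degree, this forces $dv_n=0$.

\Step{3} Each term of $\on{gr}d$ is the product of one operator of positive degree and one of negative degree. So $\on{gr}d$ is the derivation of $\on{Sym}(E)$ extending a differential on $E$, namely:
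\[
b_y\mapsto\bar y+\Phi_y,\qquad
\bar y\mapsto\sum_{y'\in\fk_n^+}\psi([y',y])\,c^{y'},\qquad
\Phi_y\mapsto-\sum_{y'\in\fk_n^+}\psi([y',y])\,c^{y'},\qquad c^y\mapsto 0.
\]
Here we set $\Phi_y=0$ for $y\in\fg_{\geq 2}((t))$. The complex $E$ is a direct sum over the spaces $\fg_jt^m$ of positive degree. The corresponding summand is:
\[
\begin{array}{ll}
\fg_j\xrightarrow{\ \simeq\ }\fg_j\to 0 & \text{if } j\geq 2,\\[2pt]
\fg_1\to\fg_1\oplus\fg_1\to\fg_1^* & \text{if } j=1,\\[2pt]
0\to\fg_j\to\fg_{2-j}^* & \text{if } j\leq 0,
\end{array}
\]
in cohomological degrees $-1,0,1$. The second complex is exact because $(f|[-,-])$ is non-degenerate on $\fg_1$. In the third, the map is $\on{ad}_f:\fg_j\to\fg_{j-2}$ up to sign, so it is surjective with kernel $\fg_j^f$.

Therefore, the cohomology of $\on{gr}C(P_n)$ lies in degree $-\nu_n$. It is the polynomial algebra on the elements $ut^m$ of positive degree, with $u$ in our basis of $\fg^f$. The filtration is exhaustive, bounded below, and has a discrete set of jumps. So the cohomology of $C(P_n)$ lies in the same degree, and its associated graded is this polynomial algebra.

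\Step{4} By Theorem \ref{t:kw} and \eqref{eq:loss}, $J^u_{(m)}$ maps $F_\lambda$ to $F_{\lambda+\deg_s(ut^m)}$, and it acts on the associated graded as $ut^m$. If its degree is negative, it kills $v_n$ because $F_{<0}=0$. The ordered monomials in the remaining modes, applied to $v_n$, are cocycles. Their symbols form the monomial basis of the polynomial algebra in Step 3, so their classes form a basis of the cohomology.
\end{proof}

\begin{cor}\label{c:universal}
The module $H^{-\nu_n}C(P_n)$ with the vector $v_n$ has the universal property of $\sW_n$. In particular, $\Psi(P_n[-\nu_n])\simeq\sW_n$.
\end{cor}

\begin{proof}
Let $v$ be a vector satisfying \eqref{eq:rel} in any $\sW$-module. We claim that the submodule generated by $v$ is spanned by the ordered monomials in the modes of positive degree, applied to $v$.

By strong generation, this submodule is spanned by all products $J^{u_1}_{(m_1)}\cdots J^{u_\ell}_{(m_\ell)}v$. We use induction on $\sum\Delta_{u_i}$. The commutator of a mode of $J^u$ and a mode of $J^{u'}$ is a combination of modes of elements of weight at most $\Delta_u+\Delta_{u'}-1$. So permuting the factors changes a product by a finite sum of products with smaller $\sum\Delta_{u_i}$. A factor of negative degree can therefore be moved to the right, where it kills $v$, and the other factors can be ordered. This proves the claim.

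Now apply the claim to $(v_n,v)$ in the direct sum of $H^{-\nu_n}C(P_n)$ and the given module. By Proposition \ref{p:gen}, the submodule it generates projects isomorphically onto the first summand. So it is the graph of a homomorphism taking $v_n$ to $v$. This homomorphism is unique because $v_n$ generates.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{}

We use the following special case of \cite[\S 3.4 and Proposition 3.7.1]{sinf}.

\begin{prop}\label{p:recog}
Let $\sD$ be a DG category with a $t$-structure compatible with filtered colimits. Let $F:\sD\to\Vect$ be continuous, $t$-exact, and conservative on $\sD^+$. Suppose that $F\simeq\colim_n\uHom(X_n,-)$ for an inverse system of objects $X_n\in\sD^\heart$.

Then $\sD^+$ is the category of bounded below discrete modules over a topological algebra whose underlying pro-vector space is $\lim_nF(X_n)$. This algebra lies in degree zero. Consequently, $\sD^+\simeq D^+(\sD^\heart)$, and $F|_{\sD^+}$ is the derived functor of its restriction to the heart.
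\end{prop}

\subsection{}

Define $\overline{\Psi}=\colim_n\uHom(\sP_n,-):\Whit\to\Vect$, with the transition maps $p(\tau_n)$. It is continuous because the $\sP_n$ are compact.

\begin{proof}[Proof of Theorem \ref{t:main}]
We verify the hypotheses of Proposition \ref{p:recog} for $\overline{\Psi}$, and then identify the heart.

\Step{1} We claim that the natural map $\Psi\to\overline{\Psi}\circ p$ is an isomorphism. By \eqref{eq:shrink} and compactness, its value on $N$ is the colimit over all $(n,n')$ of the maps:
\[
\uHom\big(P_n[-\nu_n],e_{K_{n'}^-}N\big)\to\uHom\big(\sP_n,p(e_{K_{n'}^-}N)\big).
\]
It is enough to show that these are isomorphisms for $n=n'$.

Replace $e_{K_n^-}N$ by $e_{K_n}N=e_{K_n^+}e_{K_n^-}N$. This does not change the source, since $P_n$ is $(K_n,\psi)$-equivariant. It does not change the target, since $p$ inverts $e_{K_n^+}\to\id$. The resulting map is an isomorphism by Corollary \ref{c:ff}.

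In particular, $\overline{\Psi}(\sP_n)\simeq\sW_n$ by Corollary \ref{c:universal}. By the construction of the map in Proposition \ref{p:prorep}, the class of $\id_{\sP_n}$ corresponds to $v_n$.

\Step{2} The functor $\overline{\Psi}$ is left $t$-exact by the definition of the $t$-structure. It is right $t$-exact because each $\overline{\Psi}(\sP_n)$ lies in degree zero.

Let $X\in\Whit^{\geq 0}$. By Proposition \ref{p:tstr}, the maps:
\[
H^0\uHom(\sP_n,X)\to H^0\uHom(\sP_{n+1},X)
\]
are injective. So if $H^0\overline{\Psi}(X)=0$, all these groups vanish, and $X\in\Whit^{\geq 1}$. If $\overline{\Psi}(X)=0$, we may iterate this argument. We obtain $\uHom(\sP_n,X)=0$ for all $n$, so $X=0$.

Thus $\overline{\Psi}$ is conservative on $\Whit^+$, and Proposition \ref{p:recog} gives $\Whit^+\simeq D^+(\Whit^\heart)$.

\Step{3} Next, we lift $\overline{\Psi}$ to a functor $\Psi^{enh}:\Whit^\heart\to\sW\md^\heart$. By Step 1 and the universal property of $p$, the endomorphisms $J^u_{(m)}$ of $\Psi$ descend to $\overline{\Psi}$.

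Let $X\in\Whit^\heart$. The sum of the images of all maps $\sP_n\to X$ is a subobject with the same image under $\overline{\Psi}$ as $X$. By Step 2, it equals $X$. So $\overline{\Psi}(X)$ is a quotient of a direct sum of modules $\sW_n$, compatibly with the operators $J^u_{(m)}$. The kernel is stable under these operators, so it is a $\sW$-submodule. Hence $\overline{\Psi}(X)$ has a unique $\sW$-module structure in which the $J^u_{(m)}$ act as given. This structure is functorial in $X$.

\Step{4} The functors $\overline{\Psi}:\Whit^\heart\to\Vect^\heart$ and $\on{Oblv}:\sW\md^\heart\to\Vect^\heart$ are exact, conservative, colimit preserving functors out of Grothendieck abelian categories. So both are comonadic.

The first is pro-represented by the system $\sP_n$. The second is pro-represented by the system $\sW_n$: any vector in a $\sW$-module satisfies \eqref{eq:rel} for $n\gg 0$, because $\Delta_u\geq 1$ and $s_n\to\infty$. The two comonads therefore send a vector space $U$ to:
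\[
\colim_n\Hom_{\bC}(\overline{\Psi}(\sP_n),U)\qquad\text{and}\qquad\colim_n\Hom_{\bC}(\sW_n,U).
\]
The map between them defined by $\Psi^{enh}$ is induced by the homomorphisms $\sW_n\to\Psi^{enh}(\sP_n)$ taking $v_n$ to the class of the identity. These are isomorphisms by Step 1. So $\Psi^{enh}$ is an equivalence.

\Step{5} We have obtained an equivalence $\Whit^+\simeq D^+(\sW\md^\heart)$ that takes $\sP_n$ to $\sW_n$ and $\overline{\Psi}$ to the forgetful functor. The objects $\sP_n$ compactly generate $\Whit$. Therefore, $\Whit$ is the ind-completion of the thick subcategory of $\Whit^+$ that they generate, which is $\sW\md$.
\end{proof}

\begin{rem}
By Yoneda's lemma, the complex of endomorphisms of $\Psi$ is $\lim_n\sW_n$. The transition maps are surjective, so this complex lies in degree zero. Thus the completed mode algebra of $\sW$ accounts for all natural operations on Drinfeld--Sokolov reduction, and there are no operations of non-zero degree.
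\end{rem}

\section{Applications}\label{s:app}

\subsection{Simple modules}

We first translate the theorem into a statement about ordinary modules.

\begin{cor}\label{c:simple}
\begin{enumerate}
\item If $N$ is a $(K_n,\psi)$-integrable $\hg_k$-module, then $H^iC(N)=0$ for $i\neq-\nu_n$.
\item The functor $H^{-\nu_n}C(-)$ from such modules to $\sW\md^\heart$ is exact and fully faithful. Its image is closed under subquotients. In particular, it takes simple modules to simple modules.
\item Let $S$ be a simple $\sW$-module. For every $n\gg 0$, there is a simple $(K_n,\psi)$-integrable module $N$, unique up to isomorphism, with $H^{-\nu_n}C(N)\simeq S$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1), exactness, and full faithfulness follow from Theorem \ref{t:main}, Proposition \ref{p:tstr} and Corollary \ref{c:ff}.

Let $\sA_n\subset\Whit^\heart$ be the image of the $(K_n,\psi)$-integrable modules. By Proposition \ref{p:wall}, the inclusion $\sA_n\subset\sA_{n+1}$ is that of $(L,\psi)$-integrable modules in $(K_{n+1},\psi)$-integrable modules. So $\sA_n$ is closed under subquotients in $\sA_{n'}$ for all $n'\geq n$.

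Let $X$ be a subobject in $\Whit^\heart$ of an object of $\sA_n$. By Step 3 above, $X$ is the filtered union of images of maps from finite sums of objects $\sP_{n'}$. Each such image is a subobject formed in some $\sA_{n'}$, so it lies in $\sA_n$. Hence $X\in\sA_n$, and the corresponding quotient lies in $\sA_n$ by exactness. This proves (2).

Finally, $S$ is a quotient of $\sW_n$ for all $n\gg 0$, so (3) follows from (2).
\end{proof}

\subsection{Semi-infinite cohomology}

Let $k'=-k-2h^\vee$ and $\sW'=\sW^{k'}(\fg,f)$. We use the following results of \cite[\S\S 9, 11]{sinf}. Semi-infinite cohomology of the tensor product gives a perfect pairing:
\[
\hg_k\md\otimes\hg_{k'}\md\to\Vect
\]
that is compatible with the actions of $G((t))$. Under this pairing, induction from a compact open subalgebra is dual to restriction, up to a cohomological shift.

\begin{cor}\label{c:dual}
There is a perfect pairing:
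\[
\langle-,-\rangle:\sW\md\otimes\sW'\md\to\Vect.
\]
The functor $\langle\sW_n,-\rangle$ is isomorphic to $\uHom(\sW_n',-)$, up to a shift depending only on $n$.
\end{cor}

\begin{proof}
Write $\sC=\hg_k\md$ and $\sC'=\hg_{k'}\md$. By equivariance of the pairing, averaging on $\sC$ against $\psi$ is dual to averaging on $\sC'$ against $-\psi$. So the dual of $\sC_{M,\psi}=\colim_n\sC^{K_n^+,\psi}$ is:
\[
\bigcap_n(\sC')^{K_n^+,-\psi}=(\sC')^{M,-\psi}.
\]
By Theorems \ref{t:coinv} and \ref{t:main}, this category is $\sW^{k'}(\fg,-f)\md$. The automorphism of $\fg$ that acts on $\fg_j$ by $(\sqrt{-1})^j$ takes $f$ to $-f$, and it identifies the latter category with $\sW'\md$.

Let $P_n'\in\sC'$ be induced from the character $-\psi$ of $\fk_n$, and let $X\in(\sC')^{M,-\psi}$. Since induction is dual to restriction, the pairing of $p(P_n)$ with $X$ is, up to a shift:
\[
\uHom(P_n',X)=\uHom(P_n',e_{K_n}X).
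\]
By the proof of Theorem \ref{t:coinv}, $X\mapsto e_{K_n}X$ is right adjoint to a shift of $p:(\sC')^{K_n,-\psi}\to(\sC')_{M,-\psi}$. As $p(P_n')$ corresponds to a shift of $\sW_n'$, this gives the last assertion.
\end{proof}

\end{document}
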